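\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newtheorem{definition}[theo]{{\sc Definition}}
\newtheorem{remark}[theo]{{\sc Remark}}

\title[The diameter of the diffeomorphism group]
{The Ebin metric and the diameter of the diffeomorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

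\begin{abstract}
We study the intrinsic geometry of the orbit of a Riemannian metric
under the identity component of the diffeomorphism group of a closed
$n$-manifold, $n\ge2$. We show that its diameter in the Ebin metric is
comparable to the square root of the volume, with constants depending
only on $n$. In particular, the right-invariant $H^1$ metric has
finite diameter on every such manifold. We then solve the diameter
problem of Bauer--Maor in all dimensions $n\ge5$: the right-invariant
$W^{s,p}$ metric has finite diameter if and only if either $sp\le n$,
or $sp<n+p$ and the fundamental group is finite. The same criterion
holds for spheres, and for surfaces and three-manifolds with infinite
fundamental group.
\end{abstract}

\maketitle

\section{Introduction}

In the space $\calM$ of Riemannian metrics on a closed manifold,
equipped with the Ebin metric \cite{E}, the metrics of a given total
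volume form a bounded set \cite{Cl}. A submanifold of this set need
not be bounded in its own path distance. Clarke and Rubinstein
\cite{CR} compared the two distances for the K\"ahler metrics in a
fixed class. Following Calabi, they read off the intrinsic geometry
from the volume forms, whose square roots fill out a portion of a
sphere in $L^2$. In that geometry a path of bounded length can
concentrate almost all of the volume on an arbitrarily small set.

Here we apply this idea to a different submanifold of $\calM$, the
orbit of a metric $g$ under the identity component $\Diff_0(M)$ of the
diffeomorphism group. The Ebin metric pulls back to a right-invariant
Sobolev metric of order one on the group. Whether the orbit is
intrinsically bounded is therefore a case of the following problem,
studied by Bauer and Maor \cite{BM}: for which closed $n$-manifolds
$M$ and which exponents $(s,p)$ does the right-invariant $W^{s,p}$
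metric on $\Diff_0(M)$ have finite diameter?

Questions of this kind go back to Shnirelman \cite{Sh} and
Eliashberg--Ratiu \cite{ER}, for volume-preserving and symplectic
maps. For the full group, work of Michor--Mumford,
Bauer--Bruveris--Harms--Michor, and Jerrard--Maor shows that the
distance vanishes identically when $s<1$ and $sp\le n$
\cite{MM,BBHM,JM1,JM2}. Lenells \cite{L} and
Khesin--Lenells--Misio\l{}ek--Preston \cite{KLMP} identified the
quotient by the volume-preserving subgroup, in the homogeneous $H^1$
metric, with the portion of a sphere mentioned above. Bauer and Maor
proved that the diameter is infinite when $(s-1)p\ge n$, and finite
when $M$ is a sphere and $(s-1)p<1$. This settles the case of the
circle. It leaves open the intermediate exponents on spheres, and the
finiteness question on other manifolds, even for $H^1$. We know of no
later result on either question.

Our first main result concerns the Ebin metric itself. For every
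closed connected Riemannian manifold of dimension $n\ge2$ and volume
$V$,
$$
\frac{2\pi}{\sqrt n}\sqrt V\le\diam_{\rE}\Diff_0(M)\le C_n\sqrt V,
$$
and the upper bound also holds for the full $H^1$ metric. Thus, as for
K\"ahler metrics, the size of the submanifold is governed by the
volume, whatever the topology or curvature of $M$.

Our second main result solves the diameter problem for $n\ge5$. The
$W^{s,p}$ diameter is finite if and only if
\begin{equation}\label{Criterion}
sp\le n,\qquad\hbox{or}\qquad
sp<n+p\ \hbox{ and }\ \pi_1(M)\hbox{ is finite}.
\end{equation}
The same is true for all spheres, all orientable surfaces, and all
manifolds of dimension two or three with infinite fundamental group.
Some cases in dimensions two to four remain open, and we list them in
\S\ref{RemarksSec}. The proof also gives a topological statement. When
$n\ge5$, the fundamental group is finite exactly when every element of
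$\Diff_0(M)$ is a product of a bounded number of diffeomorphisms, each
isotopic to the identity within a member of a fixed cover by small
balls. This is the smooth counterpart of the question of coarse
boundedness of homeomorphism groups, studied by Calegari--Freedman
\cite{CF} for spheres and by Mann--Rosendal \cite{MR} in general.

The main difference from \cite{CR} is the following. By the
Calabi--Yau Theorem, a K\"ahler metric in a given class is determined
by its volume form. For diffeomorphisms, Moser's theorem \cite{Mo}
gives only a surjection onto the volume forms, with
infinite-dimensional fibers. We show that distances along the fibers
collapse as one moves toward suitable measures supported on a finite
set. To reach a given diffeomorphism, we concentrate the volume near
that set, perform the diffeomorphism at almost no cost, and return.

Several of the devices we use are borrowed. Conjugation by the
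contraction of a ball is the method of \cite{BM}. Transport by a
moving bump comes from \cite{MM,BBHM}, and the squeezing of parallel
tubes before transporting them from \cite{JM1}. Compression onto a
skeleton is used by Burago--Ivanov--Polterovich \cite{BIP} and Tsuboi
\cite{T1,T2}, whose boundedness theorem is an essential input for our
second result. The new steps are Proposition \ref{HypersurfaceProp},
by which isotopies supported near a hypersurface can be replaced by
arbitrarily short ones, and Proposition \ref{BallsToArcsProp}, which
reduces arbitrarily embedded balls to arcs.

Throughout, $(M,g)$ is a closed connected Riemannian manifold of
dimension $n\ge2$, with Riemannian density $dV$ and volume $V$, and
$G=\Diff_0(M)$. We assume $s\ge0$ and $1<p<\infty$. An isotopy $f_t$
is smooth and starts at the identity, and its velocity is
$v_t=\dot f_t\circ f_t^{-1}$. We write $\|\cdot\|_{s,p}$ for the
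Sobolev--Slobodeckij norm, with
$\|v\|_{1,p}^p=\int_M(|v|^p+|\nabla v|^p)\,dV$, and set
$$
|f|_{s,p}=\inf\Big\{\int_0^1\|v_t\|_{s,p}\,dt\,:\,f_1=f\Big\},
\qquad
\diam_{s,p}G=\sup_{f\in G}|f|_{s,p}.
$$
The right-invariant distance between $f$ and $h$ is $|fh^{-1}|_{s,p}$.

In \S\ref{InducedSec} we compute the induced metric and derive the
lower bounds. In \S\ref{CollapseSec} we estimate the cost of
collapsing balls and tubes. These estimates are combined in
\S\ref{VolumeSec} to bound the diameter by the volume (Theorem
\ref{VolumeThm} and Corollary \ref{EbinCor}). In \S\ref{HigherSec} we
prove the fragmentation result (Theorem \ref{FragThm}) and the
criterion \eqref{Criterion} (Theorem \ref{ClassThm}).

\section{The induced metric}\label{InducedSec}

\subsection{The sphere of volume forms}

The Ebin norm of $k\in T_g\calM$ is $(\int_M|k|_g^2\,dV)^{1/2}$, and
the Ebin metric is invariant under diffeomorphisms. Since
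$\partial_tf_t^*g=f_t^*L_{v_t}g$, the path $f_t^*g$ has speed
$\|L_{v_t}g\|_{L^2}$. Define $|f|_{\rE}$ and $\diam_{\rE}G$ as above,
using this speed. Let $J_f=f^*dV/dV$.

\begin{prop}\label{SphereProp}
For all $f\in G$,
$$
\frac{4\sqrt V}{\sqrt n}\cos^{-1}\Big(\frac1V\int_M\sqrt{J_f}\,dV\Big)
\le|f|_{\rE}\le2|f|_{1,2}.
$$
In particular, $\diam_{\rE}G\ge2\pi\sqrt{V/n}$.
\end{prop}

\begin{proof}
Pointwise, $\frac2{\sqrt n}|\dv v|\le|L_vg|\le2|\nabla v|$. This gives
the upper bound. Along an isotopy,
$\partial_t\log J_{f_t}=(\dv v_t)\circ f_t$, so for every $q\ge1$,
\begin{equation}\label{RootEq}
\big\|\partial_t\big(qJ_{f_t}^{1/q}\big)\big\|_{L^q}=\|\dv v_t\|_{L^q}.
\end{equation}
Take $q=2$. As in \cite[\S4]{CR} and \cite{KLMP}, the path
$2\sqrt{J_{f_t}}$ lies on the sphere of radius $2\sqrt V$ in $L^2$.
It is at least as long as the arc of the great circle joining its
endpoints, which gives the lower bound. By Moser's theorem, every
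smooth positive function with integral $V$ is $J_f$ for some $f\in G$.
Hence $\int_M\sqrt{J_f}\,dV$ can be arbitrarily small.
\end{proof}

\subsection{Obstructions to finite diameter}

We use the following standard facts about Sobolev spaces (see
\cite{AH,ET}), together with their invariance under diffeomorphisms
and under multiplication by smooth functions.

\begin{itemize}
\item[(S1)] If $k\le s\le k+1$ with $k$ an integer, then
$\|v\|_{s,p}\le C\|v\|_{k,p}^{k+1-s}\|v\|_{k+1,p}^{s-k}$.
\item[(S2)] If $sp>n$, then $\sup|v|\le C\|v\|_{s,p}$. If $sp\ge n$,
then $\|v\|_{L^q}\le Cq^{1-1/p}\|v\|_{s,p}$ for all $q\ge p$, with $C$
independent of $q$.
\item[(S3)] If $sp\le n$, points have zero capacity: there are
$\eta_j\in C_c^\infty(\RR^n)$, supported in $B(0,1/j)$ and equal to
$1$ near $0$, with $\|\eta_j\|_{s,p}\to0$.
\end{itemize}

The first case of the next proposition is due to Bauer--Maor
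\cite{BM}, and we recall their argument. The second uses displacement
in the universal cover, as in \cite{MR}.

\begin{prop}\label{InfiniteProp}
If $sp\ge n+p$, or if $sp>n$ and $\pi_1(M)$ is infinite, then
$\diam_{s,p}G=\infty$.
\end{prop}

\begin{proof}
In the first case, \eqref{RootEq} and (S2), applied to $\dv v_t$, give
$$
q\|J_f^{1/q}-1\|_{L^q}\le Cq^{1-1/p}|f|_{s,p}.
$$
Choose $f$ with $J_f\le2^{-q}$ on a set of volume $V/2$. Then
$|f|_{s,p}\ge cq^{1/p}$ with $c>0$ independent of $q$.

In the second case, fix points $\tilde x,\tilde y$ of the universal
cover $\tilde M$ lying over distinct points $x,y$. The number
$d(\tilde f\tilde x,\tilde f\tilde y)$ is the same for all lifts
$\tilde f$ of $f$. Lifting an isotopy and using (S2), we get
\begin{equation}\label{LiftEq}
d(\tilde f\tilde x,\tilde f\tilde y)\le d(\tilde x,\tilde y)+C|f|_{s,p}.
\end{equation}
Since $n\ge2$, the preimage of $M\setminus\{y\}$ in $\tilde M$ is
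connected, and it is unbounded. Dragging $x$ along a suitable path
while fixing $y$ therefore makes the left side arbitrarily large.
\end{proof}

\section{Collapsing balls and tubes}\label{CollapseSec}

\subsection{Negligible sets}

A \emph{length function} on $G$ is a function $|\cdot|:G\to[0,\infty)$
with $|\id|=0$, $|f^{-1}|=|f|$ and $|fh|\le|f|+|h|$. It need not be
invariant under conjugation. For $U\subset M$ open, let $G(U)$ be the
group of endpoints of isotopies with compact support in $U$, and put
$$
D(U)=\sup_{f\in G(U)}|f|.
$$
Then $D$ is monotone, and subadditive on disjoint unions. Since
$hG(U)h^{-1}=G(h(U))$,
\begin{equation}\label{ConjEq}
D(U)\le2|h|+D(h(U)),\qquad h\in G.
\end{equation}
We also recall the fragmentation lemma \cite[Chapter 2]{Ba}: if $U$ is
the union of open sets $O_\alpha$, then the groups $G(O_\alpha)$
generate $G(U)$.

\begin{definition}
A compact set $Z\subset M$ is \emph{negligible} if it has open
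neighborhoods $U$ with $D(U)$ arbitrarily small. It is \emph{locally
negligible} if each of its points has a negligible compact
neighborhood in $Z$.
\end{definition}

Compact subsets and finite disjoint unions of negligible sets are
negligible. Until the end of \S\ref{VolumeSec} the length function is
$|\cdot|=|\cdot|_{s,p}$, and we write
$$
\beta=1+\frac np-s.
$$
Thus $\beta>0$ means $sp<n+p$, and $\beta\ge1$ means $sp\le n$. Fix
$r_0\le1$ so that $10r_0$ is less than the injectivity radius, and so
that in normal coordinates on any ball of radius $10r_0$ the
eigenvalues of $g$ lie in $[1/2,2]$ and the Christoffel symbols are
bounded by $1$.

\begin{lem}\label{BallLem}
Assume $\beta>0$. Let $U$ be the union of $N$ balls $B(q_i,r)$, where
$r\le r_0$ and the balls $B(q_i,2r)$ are disjoint. Then
$$
D(U)\le CN^{1/p}r^\beta,
$$
with $C=C(M,g,s,p)$. If $s=1$ and $p\le n$, then $C$ depends only on
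$n$.
\end{lem}

\begin{proof}
Fix a cutoff function $\chi$ on $\RR^n$, equal to $1$ on $B(0,1)$ and
supported in $B(0,2)$. Put $\rho=re^{-t}$. Let $h_t$, $t\ge0$, be the
isotopy whose velocity is $v_t(x)=-\chi(x/\rho)\,x$ in normal
coordinates at each $q_i$, and zero elsewhere. On $B(q_i,r)$ we have
$h_t(x)=e^{-t}x$. The support of $v_t$ has volume at most
$C_nN\rho^n$, and $|\nabla^kv_t|\le C\rho^{1-k}$. By (S1),
$\|v_t\|_{s,p}\le CN^{1/p}\rho^\beta$. Hence
$|h_t|\le C\beta^{-1}N^{1/p}r^\beta$ for all $t$.

Let $f\in G(U)$ be generated by vector fields $w_\tau$,
$0\le\tau\le1$, supported in $U$. Then $h_tfh_t^{-1}$ is generated by
the fields $e^{-t}w_\tau(e^tx)$, whose norms are $O(e^{-\beta t})$ by
the same computation. Now let $t\to\infty$ in
$|f|\le2|h_t|+|h_tfh_t^{-1}|$.

When $s=1$ and $p\le n$, we have $|v_t|+|\nabla v_t|\le C_n$ and
$\beta\ge1$, which gives the last assertion.
\end{proof}

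For $s=1$ and $p=2$ the bound is a multiple of $\sqrt{\Vol(U)}$, as in
Clarke's estimate for the ambient distance \cite{Cl}. Combining the
lemma with \eqref{ConjEq} gives the following test.

\begin{cor}\label{TestCor}
Assume $\beta>0$, and let $Z$ be compact. If for every $\eps>0$ there
is $h\in G$ with $|h|<\eps$ and $\diam h(Z)<\eps$, then $Z$ is
negligible.
\end{cor}

\subsection{Points and arcs}

By a \emph{chart} we mean any smooth embedding $\kappa:\RR^n\to M$.
When working in a chart we identify $\RR^n$ with its image and write
$x=(x_1,x')\in\RR\times\RR^{n-1}$. For vector fields supported in a
fixed compact subset of $\RR^n$, the Euclidean Sobolev norm and the
norm on $M$ are equivalent, with constants depending on $\kappa$. An
\emph{arc} is the image of $[-1,1]\times\{0\}$ under a chart.

\begin{lem}\label{PointLem}
Assume $sp\le n$.

{\rm(i)} Let $f\in G(U)$, let $P\subset M$ be finite, and let
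$\eps>0$. Then $f=hf'$ with $|h|<\eps$ and $f'\in G(U\setminus P)$.

{\rm(ii)} Every arc is negligible.
\end{lem}

\begin{proof}
(i) Let $f_t$ be an isotopy ending at $f$ with compact support in $U$,
and let $v_t$ be its velocity. By (S3) there are smooth functions
$\zeta_j$ on $M$, equal to $1$ near $P$, with $\|\zeta_j\|_{s,p}\to0$.
Let $h_t$ be the isotopy with velocity $(\zeta_j\circ f_t^{-1})\,v_t$.
Its length is at most $C\|\zeta_j\|_{s,p}$, where $C$ depends on the
isotopy $f_t$ but not on $j$. It has compact support in $U$, and by
uniqueness for ordinary differential equations $h_t=f_t$ on
$\{\zeta_j=1\}$. So $h_t^{-1}f_t$ has compact support in
$U\setminus P$. Take $h=h_1$ with $j$ large.

(ii) Let $0<\delta<1$ and $j>1/\delta$. Consider the flow of
$\eta_j(x-(t-1)e_1)\,e_1$ for $0\le t\le2-\delta$. It preserves the
$x_1$-axis, carries $-e_1$ to $(1-\delta)e_1$, and fixes $e_1$. It
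therefore maps the arc onto $[1-\delta,1]\times\{0\}$. Its length
tends to zero as $j\to\infty$, so Corollary \ref{TestCor} applies.
\end{proof}

\subsection{Bundles of tubes}\label{TubeSubsec}

Fix a chart and $0<r\le1$. For $c\in\RR^{n-1}$ let
$Q_r(c)=c+(-r,r)^{n-1}$. An \emph{$r$-bundle} is a finite union of
tubes $(-1,1)\times Q_r(c)$, with $c\in[-2,2]^{n-1}$, for which the
cubes $Q_{2r}(c)$ are disjoint. Its \emph{axes} are the arcs
$[-1,1]\times\{c\}$.

Fix a cutoff function $\zeta$ on $\RR^n$, equal to $1$ on $[-1,1]^n$
and supported in $(-2,2)^n$. Given an $r$-bundle and $0<\rho\le r$,
define
\begin{equation}\label{ThinEq}
\xi_\rho(x)=-\zeta\Big(x_1,\frac{x'-c}\rho\Big)\,(0,x'-c)
\qquad\hbox{on }(-2,2)\times Q_{2r}(c),
\end{equation}
and $\xi_\rho=0$ elsewhere.

\begin{lem}\label{TubeLem}
Assume $sp\le n$. If $T$ is an $r$-bundle of $N$ tubes, then
$D(T)\le CN^{1/p}r^{\beta-1/p}$, where $C$ depends on the chart but
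not on $r$ or $T$.
\end{lem}

\begin{proof}
Let $\theta_t$ be the isotopy with velocity $\xi_\rho$, where
$\rho=re^{-t}$. On each tube it multiplies $x'-c$ by $e^{-t}$. The
support of $\xi_\rho$ has volume at most $CN\rho^{n-1}$, and
$|\nabla^k\xi_\rho|\le C\rho^{1-k}$. By (S1),
$\|\xi_\rho\|_{s,p}\le CN^{1/p}\rho^{\beta-1/p}$. Since
$\beta\ge1>1/p$, integration gives
$|\theta_t|\le CN^{1/p}r^{\beta-1/p}$ for all $t$. The union of the
axes is negligible by Lemma \ref{PointLem}(ii), so
$D(\theta_t(T))\to0$. We conclude by \eqref{ConjEq}.
\end{proof}

Bundles arise from contractions along a coordinate direction. Given
$0<\delta<1$, fix $\phi\in C_c^\infty(-1,1)$ with $\phi'>-1$ and
$t+\phi(t)=\delta t$ for $|t|\le1/2$. For
$\chi\in C_c^\infty((-1,1)^{n-1})$ with $0\le\chi\le1$, put
\begin{equation}\label{ShearEq}
h_\chi(x)=\big(x_1+\chi(x')\phi(x_1),\,x'\big).
\end{equation}
This map is increasing on each line parallel to $e_1$, and it is a
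diffeomorphism supported in $(-1,1)^n$.

\begin{lem}\label{ShearLem}
For every $0<r\le1$, the map $h_\chi$ is a product of $4^{n-1}$
diffeomorphisms, each belonging to $G(T)$ for an $r$-bundle $T$ all of
whose cubes $Q_r(c)$ meet $\supp\chi$.
\end{lem}

\begin{proof}
Take a partition of unity subordinate to the cubes $Q_r(c)$,
$c\in r\ZZ^{n-1}$. Group its members according to the class of $c$
modulo $4r\ZZ^{n-1}$, and let $\sigma_1,\dots,\sigma_{4^{n-1}}$ be the
sums over the classes. Put $\chi_0=0$ and
$\chi_j=(\sigma_1+\dots+\sigma_j)\chi$. Then $h_\chi$ is the product
of the maps $h_{\chi_j}h_{\chi_{j-1}}^{-1}$. The $j$-th of these is
the endpoint of the isotopy
$h_{\chi_{j-1}+t\sigma_j\chi}\,h_{\chi_{j-1}}^{-1}$. That isotopy is
supported in $I\times\supp(\sigma_j\chi)$, where $I\subset(-1,1)$ is a
compact interval containing $\supp\phi$. This set is a compact subset
of a bundle of the required kind.
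\end{proof}

\section{Intrinsic diameter and volume}\label{VolumeSec}

In this section we assume
\begin{equation}\label{RangeEq}
sp\le n\qquad\hbox{and}\qquad(s-1)p<1.
\end{equation}
This includes $H^1$ in every dimension $n\ge2$.

\subsection{Concentrating the volume on a finite set}

A \emph{cell} is the image under a chart of a set
$\{te:|e|=1,\ 0\le t\le\ell(e)\}$, where $\ell$ is a continuous
positive function on the unit sphere. Its \emph{center} is the image
of the origin.

\begin{prop}\label{CellProp}
Let $C_1,\dots,C_N$ be cells with disjoint interiors, with
$C_i\subset B(q_i,r)$ and $r\le r_0$. Suppose that each ball
$B(q_i,2r)$ meets at most $m$ of the balls $B(q_j,2r)$, itself
included, and that $K=\bigcup\partial C_i$ is locally negligible. Then
the interior $U$ of $\bigcup C_i$ satisfies
$$
D(U)\le2mCN^{1/p}r^\beta,
$$
where $C$ is the constant of Lemma \ref{BallLem}.
\end{prop}

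\begin{proof}
Let $P$ be the set of centers. Radial projection in each cell defines
a continuous retraction $\pi:\bigcup C_i\setminus P\to K$.

We first approximate $\pi$ by diffeomorphisms of bounded length. In
each cell take a vector field $\lambda_j(x)\,x$, where $\lambda_j\ge0$
is smooth, compactly supported in the interior of the cell, and
positive on $\{te:t\le\ell(e)-1/j\}$. Let $\psi_j$ be the flow of these
fields for a time so long that all points with $t\ge1/j$ are carried
into $\{t\ge\ell(e)-1/j\}$. Then $\psi_j\to\pi$ uniformly on compact
subsets of $\bigcup C_i\setminus P$. The cells can be divided into $m$
families so that within each family the balls $B(q_i,2r)$ are
disjoint. By Lemma \ref{BallLem},
$$
|\psi_j|\le mCN^{1/p}r^\beta\qquad\hbox{for all }j.
$$

Next we claim that
\begin{equation}\label{CollapseEq}
\lim_{j\to\infty}|\psi_jf'\psi_j^{-1}|=0
\qquad\hbox{for every }f'\in G(U\setminus P).
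\end{equation}
The diffeomorphisms with this property form a subgroup. Cover
$U\setminus P$ by open sets $O$ such that $\overline O$ is a compact
subset of $U\setminus P$ and $\pi(\overline O)$ is negligible. By the
fragmentation lemma it is enough to treat $f'\in G(O)$. In that case
$\psi_jf'\psi_j^{-1}\in G(\psi_j(O))$, and $\psi_j(O)$ lies in any
given neighborhood of $\pi(\overline O)$ once $j$ is large. This
proves \eqref{CollapseEq}.

Finally, given $f\in G(U)$ and $\eps>0$, write $f=hf'$ as in Lemma
\ref{PointLem}(i). Then
$|f|\le\eps+2|\psi_j|+|\psi_jf'\psi_j^{-1}|$. Let $j\to\infty$ and
then $\eps\to0$.
\end{proof}

When the cells cover $M$, the volume forms $\psi_j^*dV$ concentrate on
$P$, and $|\psi_jf'\psi_j^{-1}|$ is the distance between $\psi_j$ and
$\psi_jf'$. So \eqref{CollapseEq} is the collapse described in the
introduction. The number of factors in the fragmentation of $f'$ is
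not controlled, but it is fixed before $j$ tends to infinity.

\subsection{Hypersurfaces}

To apply Proposition \ref{CellProp} we must know that the walls of the
cells are locally negligible. We begin with flat walls.

\begin{lem}\label{CrossLem}
In any chart, the set
$X=\{x\in[-\frac12,\frac12]^n:x_1x_2\cdots x_n=0\}$ is negligible.
\end{lem}

\begin{proof}
Fix $0<\delta<1$, and let
$X'=\{x'\in[-\frac12,\frac12]^{n-1}:x_2\cdots x_n=0\}$. For $r<1/2$,
choose $\chi$ in \eqref{ShearEq} equal to $1$ on $X'$ and supported in
the $r$-neighborhood of $X'$. At each point of $X$ either $x_1=0$ or
$x'\in X'$. In both cases $h_\chi(x)=(\delta x_1,x')$, and in
particular $h_\chi(X)\subset X$.

A bundle whose cubes meet $\supp\chi$ has at most $Cr^{2-n}$ tubes.
By Lemmas \ref{TubeLem} and \ref{ShearLem},
$$
|h_\chi|\le Cr^{(2-n)/p}\,r^{\beta-1/p}=Cr^{1+1/p-s}.
$$
By \eqref{RangeEq} this tends to zero with $r$. Composing $n$ such
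maps, one for each coordinate direction, we obtain $h$ with $|h|$
arbitrarily small and $h(X)=\delta X$. Now apply Corollary
\ref{TestCor}.
\end{proof}

\begin{prop}\label{HypersurfaceProp}
A finite union of compact subsets of smooth embedded hypersurfaces is
locally negligible.
\end{prop}

\begin{proof}
Let $Z$ be a compact part of the union that lies in a chart. Consider
the closed cubes of the grid $\rho\ZZ^n$ that meet $Z$. There are
$N\le C\rho^{1-n}$ of them, and the interior $U$ of their union
contains $Z$. They are cells. Near each of its points, the union of
their boundaries is contained in a translated and rescaled copy of
$X$, so it is locally negligible by Lemma \ref{CrossLem}. For small
$\rho$, Proposition \ref{CellProp} applies with $r=C\rho$ and with $m$
independent of $\rho$. Hence
$$
D(U)\le C\rho^{(1-n)/p+\beta}=C\rho^{1+1/p-s}\to0
\qquad\hbox{as }\rho\to0.
$$
Thus $Z$ is negligible.
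\end{proof}

\subsection{The diameter bound}

We can now prove the first main result.

\begin{theo}\label{VolumeThm}
If \eqref{RangeEq} holds, then $\diam_{s,p}G<\infty$. Moreover, for
$1<p\le n$ and every open set $U\subset M$,
$$
|f|_{1,p}\le C_n\Vol(U)^{1/p}\qquad\hbox{for all }f\in G(U),
$$
where $C_n$ depends only on $n$.
\end{theo}

\begin{proof}
For $r\le r_0$, let $P$ be a maximal subset of $M$ whose points are at
mutual distance at least $r$. For $q\in P$ let
$$
C_q=\{x\in M:d(x,q)\le d(x,q')\hbox{ for all }q'\in P\}.
$$
Then $B(q,r/2)\subset C_q\subset B(q,r)$, and these sets cover $M$.

Let $x\in C_q$, and let $y\ne x$ lie on the minimizing geodesic from
$q$ to $x$. For $q'\in P\setminus\{q\}$,
$$
d(y,q')\ge d(x,q')-d(x,y)\ge d(x,q)-d(x,y)=d(y,q).
$$
Equality throughout is impossible, since geodesics do not branch. So
$y$ is strictly closer to $q$ than to the other points of $P$. It
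follows that $C_q$ is star-shaped in normal coordinates, with a lower
semicontinuous radial function. That function is also upper
semicontinuous because $C_q$ is closed. Hence the $C_q$ are cells with
disjoint interiors.

The union of their boundaries is the union of the compact sets
$C_q\cap C_{q'}$, $q\ne q'$. Along such a set, $d(\cdot,q)$ and
$d(\cdot,q')$ are smooth and equal, and have different gradients. So
it lies in a smooth hypersurface. By Proposition
\ref{HypersurfaceProp}, the union of the boundaries is locally
negligible. By comparing volumes we may take $m\le C_n$ in Proposition
\ref{CellProp}. Using all the cells, with $r=r_0$, we get
$D(M)<\infty$.

Now let $f\in G(U)$ be the endpoint of an isotopy supported in a
compact set $S\subset U$, and use only the $N$ cells that meet $S$.
The interior of their union contains $S$. For small $r$ they lie in
$U$, so $Nr^n\le C_n\Vol(U)$. Proposition \ref{CellProp} gives
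\begin{equation}\label{ScaleEq}
|f|_{s,p}\le Cr^{1-s}\Vol(U)^{1/p},
\end{equation}
and for $s=1$ the constant depends only on $n$.
\end{proof}

Taking $p=2$ and $U=M$, and using Proposition \ref{SphereProp}, we
obtain the two-sided estimate.

\begin{cor}\label{EbinCor}
For every closed connected Riemannian manifold of dimension $n\ge2$,
$$
\frac{2\pi}{\sqrt n}\sqrt V\le\diam_{\rE}G\le2\diam_{1,2}G
\le C_n\sqrt V.
$$
\end{cor}

The lower bound in Proposition \ref{SphereProp} depends only on
$f^*g$. So the intrinsic diameter of the orbit
$\{f^*g:f\in G\}\subset\calM$ also lies between $2\pi\sqrt{V/n}$ and
$C_n\sqrt V$.

\begin{remark}
{\rm
If $s<1$ and $sp\le n$, letting $r\to0$ in \eqref{ScaleEq} recovers
the vanishing theorem of Jerrard--Maor \cite{JM1,JM2}. The order $s=1$
is the only one at which \eqref{ScaleEq} does not depend on the size
of the cells.
}
\end{remark}

\section{Higher order metrics and fragmentation}\label{HigherSec}

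When $(s-1)p\ge1$ the estimate in Lemma \ref{CrossLem} no longer tends
to zero. We use instead the following consequence of the uniform
simplicity of $G$.

\begin{theo}\label{TsuboiThm}
{\rm(Tsuboi \cite{T1,T2}; see also \cite{BIP})}
Suppose that $n\ne2,4$, or that $M$ is a sphere. There is an integer
$k$ such that, for any $f,h\in G$ with $h\ne\id$, the element $f$ is a
product of at most $k$ conjugates of $h$ and $h^{-1}$. In particular,
every $f\in G$ is a product of at most $k$ elements, each belonging to
$G(\kappa(\RR^n))$ for some chart $\kappa$.
\end{theo}

The charts in this statement depend on $f$ and may be arbitrarily
distorted. Our length functions are not invariant under conjugation,
so the theorem does not by itself bound them. Indeed, by Proposition
\ref{InfiniteProp} some of them are unbounded.

\subsection{From balls to arcs}

The bound in the next proposition is independent of the chart.

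\begin{prop}\label{BallsToArcsProp}
Let $|\cdot|$ be any length function on $G$. Suppose that

{\rm(a)} $M$ has an open cover $U_1,\dots,U_m$ with $D(U_i)\le a$ for
all $i$;

{\rm(b)} every finite disjoint union of arcs has an open neighborhood
$W$ with $D(W)\le b$.

\noindent Then for every chart $\kappa$,
$$
D(\kappa(\RR^n))\le a+2n\,4^{n-1}(2ma+b).
$$
Consequently, $|\cdot|$ is bounded on $G$ if $n\ne2,4$ or $M$ is a
sphere.
\end{prop}

\begin{proof}
Let $f\in G(\kappa(\RR^n))$. After rescaling the chart we may assume
that $f\in G((-\frac12,\frac12)^n)$. Fix a partition of unity
$\sigma_1,\dots,\sigma_m$ on $M$ with $\supp\sigma_i\subset U_i$.

We claim that if $r$ is small enough, depending on $\kappa$, then
every $r$-bundle $T$ satisfies
\begin{equation}\label{BundleEq}
D(T)\le2ma+b.
\end{equation}
Let $\theta_t$ be the flow of the time-independent field $\xi_r$ in
\eqref{ThinEq}. For large $t$, the set $\theta_t(T)$ lies in the
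neighborhood $W$ of the axes provided by (b). To estimate
$|\theta_t|$, define
$$
\xi^i(x)=\sigma_i(\kappa(x_1,c))\,\xi_r(x)
\qquad\hbox{on }(-2,2)\times Q_{2r}(c),
$$
and $\xi^i=0$ elsewhere. The coefficients $\sigma_i(\kappa(x_1,c))$
sum to $1$ and are constant along the orbits of $\xi_r$. Hence the
flows of the $\xi^i$ commute, and their product is $\theta_t$. Since
$\kappa$ is uniformly continuous on $[-4,4]^n$, the field $\xi^i$ has
compact support in $U_i$ when $r$ is small. Therefore
$|\theta_t|\le ma$ for all $t$, and \eqref{BundleEq} follows from
\eqref{ConjEq}.

Now take $\chi=1$ on $[-\frac12,\frac12]^{n-1}$ in \eqref{ShearEq}.
The number of factors in Lemma \ref{ShearLem} does not depend on $r$,
so $|h_\chi|\le4^{n-1}(2ma+b)$. Composing $n$ such maps, one for each
coordinate direction, gives $h$ with
$$
|h|\le n\,4^{n-1}(2ma+b),\qquad
h(x)=\delta x\quad\hbox{on }[-\tfrac12,\tfrac12]^n.
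$$
For small $\delta$ the image of this cube lies in some $U_i$. Then
$|f|\le2|h|+a$ by \eqref{ConjEq}. The last assertion follows from
Theorem \ref{TsuboiThm}.
\end{proof}

\subsection{Fragmentation with respect to a fixed cover}

Let $\calU=\{U_1,\dots,U_m\}$ be a cover of $M$ by open balls of
radius at most $r_0$. Let $\nu(f)$ be the least number of factors
needed to write $f$ as a product of elements of $\bigcup G(U_i)$. By
the fragmentation lemma, $\nu$ is a length function. It satisfies (a)
with $a=1$.

To verify (b) we use the fact that, when $\pi_1(M)$ is finite, an arc
of any length can be contracted in a bounded number of uniformly small
steps. This is the simplest case of the theorem of Calder--Siegel on
the width of homotopies \cite{CS}.

\begin{lem}\label{ArcLem}
Suppose that $n\ge4$ and $\pi_1(M)$ is finite, or that $M$ is a
sphere. There is a constant $L$ such that, for every finite disjoint
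union of arcs $A$, some $h\in G$ with $\nu(h)\le L$ maps $A$ into a
member of $\calU$.
\end{lem}

\begin{proof}
Let $M$ be a sphere, and fix a small closed ball $B\subset U_1$. Some
interior point of $B$ is not in $A$, so an element of $G(U_1)$ moves
$A$ off $B$. A fixed element of $G$ maps $M\setminus B$ into $U_1$.
This proves the lemma for spheres.

Now let $n\ge4$ with $\pi_1(M)$ finite. Choose smooth functions
$\chi_i:M\to[0,1]$, supported in $U_i$, such that the sets
$\{\chi_i=1\}$ cover $M$. Choose $0<\delta<r_0$ so that the closed
$\delta$-neighborhood of $\supp\chi_i$ lies in $U_i$ for each $i$. For
maps $A\to M$, let $d$ denote the uniform distance.

\smallskip
\emph{Step 1.} We show that if $\gamma:A\to M$ is an embedding,
$\alpha:A\to M$ is smooth, and $d(\gamma,\alpha)<\delta$, then there
are $h\in G$ with $\nu(h)\le m$ and $d(h\gamma,\alpha)$ arbitrarily
small.

Fix $i$, and consider the homotopy
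$$
\gamma_t(y)=\exp_{\alpha(y)}\Big(\big(1-t\chi_i(\alpha(y))\big)
\exp_{\alpha(y)}^{-1}\gamma(y)\Big),\qquad0\le t\le1.
$$
It is stationary outside the compact set
$A_0=\alpha^{-1}(\supp\chi_i)$, and the track of $A_0$ lies in $U_i$.
Choose a neighborhood $A_1$ of $A_0$ in $A$ such that the track of
$\overline{A_1}$ also lies in $U_i$. A double point
$\gamma_t(y)=\gamma_t(y')$ imposes $n$ conditions on three parameters,
and a zero of $d\gamma_t$ imposes $n$ conditions on two. Since
$n\ge4$, general position gives an arbitrarily small perturbation of
the homotopy, supported in $A_1\times(0,1]$, that consists of
embeddings. By the isotopy extension theorem \cite[Chapter 8]{H}, the
perturbed homotopy is induced by an isotopy of $M$ with compact
support in $U_i$.

Thus $\gamma_1$ is a uniform limit of maps $h_i\gamma$ with
$h_i\in G(U_i)$. Passing from $\gamma$ to $\gamma_1$ does not increase
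the distance to $\alpha$ at any point, and makes it zero where
$\chi_i\circ\alpha=1$. Apply this for $i=1,\dots,m$ in turn, each time
to the embedding just obtained and with error less than $\eps$, where
$d(\gamma,\alpha)+m\eps<\delta$. The result is within $m\eps$ of
$\alpha$.

\smallskip
\emph{Step 2.} The universal cover $\tilde M$ is compact. Triangulate
it with simplices of diameter less than $\delta/2$, and let $\Gamma$
be the $1$-skeleton. Since $\tilde M$ is simply connected, there is a
homotopy $H_t:\Gamma\to\tilde M$ from the inclusion to a constant map.
Choose $0=t_1<\dots<t_k=1$ so that consecutive maps $H_{t_j}$ are at
distance less than $\delta/2$. These choices do not depend on $A$.

The inclusion $\gamma:A\to M$ lifts to $\tilde M$. By simplicial
approximation, the lift is within $\delta/2$ of a map
$\tilde\alpha:A\to\Gamma$. Project the maps $H_{t_j}\circ\tilde\alpha$
to $M$ and smooth them. We obtain smooth maps
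$\alpha_1,\dots,\alpha_k$ with $d(\gamma,\alpha_1)<\delta$,
$d(\alpha_j,\alpha_{j+1})<\delta$, and $\alpha_k$ constant. Applying
Step 1 $k$ times gives $h$ with $\nu(h)\le km$ such that $h(A)$ is
arbitrarily close to a point. Then $h(A)$ lies in a member of $\calU$.
\end{proof}

\begin{theo}\label{FragThm}
Suppose that $n\ge5$ or that $M$ is a sphere. Then $\nu$ is bounded on
$\Diff_0(M)$ if and only if $\pi_1(M)$ is finite.
\end{theo}

\begin{proof}
Let $\pi_1(M)$ be finite. If $h(A)\subset U_i$ as in Lemma
\ref{ArcLem}, then $W=h^{-1}(U_i)$ satisfies $D(W)\le2L+1$ for the
length function $\nu$, by \eqref{ConjEq}. So $\nu$ is bounded by
Proposition \ref{BallsToArcsProp}.

Conversely, an element of $G(U_i)$ has a lift to $\tilde M$ that moves
points by at most $2r_0$. Hence \eqref{LiftEq} holds with $\nu(f)$ in
place of $|f|_{s,p}$. As before, $\nu$ is then unbounded if $\pi_1(M)$
is infinite.
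\end{proof}

\subsection{The criterion for finite diameter}

Our second main result now follows.

\begin{theo}\label{ClassThm}
Let $M$ be a closed connected manifold of dimension $n\ge2$, and let
$s\ge0$ and $1<p<\infty$. Suppose that $n\ge5$, or that $M$ is a
sphere, or that $n\le3$ and $\pi_1(M)$ is infinite. Then
$\diam_{s,p}\Diff_0(M)$ is finite if and only if
$$
sp\le n,\qquad\hbox{or}\qquad
sp<n+p\ \hbox{ and }\ \pi_1(M)\hbox{ is finite}.
$$
Moreover, the condition $sp\le n$ implies finite diameter for every
$M$ with $n\ne4$.
\end{theo}

\begin{proof}
The condition is necessary by Proposition \ref{InfiniteProp}.

Suppose that $sp\le n$. If $n=2$, then $(s-1)p\le2-p<1$, and Theorem
\ref{VolumeThm} applies. If $n\ne2,4$ or $M$ is a sphere, apply
Proposition \ref{BallsToArcsProp} to $|\cdot|_{s,p}$. Hypothesis (a)
holds by Lemma \ref{BallLem}, and (b) holds with $b=1$ by Lemma
\ref{PointLem}(ii).

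Suppose that $sp<n+p$ and $\pi_1(M)$ is finite. Under our hypotheses
$n\ge5$ or $M$ is a sphere, so $\nu$ is bounded by Theorem
\ref{FragThm}. Lemma \ref{BallLem} gives $|f|_{s,p}\le C\nu(f)$, which
completes the proof.
\end{proof}

\section{Remarks and open questions}\label{RemarksSec}

\subsection{The remaining low-dimensional cases}

In dimensions two and three, our results leave undecided only the
range $n<sp<n+p$ on manifolds with finite nontrivial fundamental
group. There the general position argument in Lemma \ref{ArcLem}
fails.

In dimension four we have proved that \eqref{Criterion} is necessary.
We have proved that it is sufficient for $S^4$, and for every $M$ in
the range \eqref{RangeEq}. In the other cases where \eqref{Criterion}
holds, Proposition \ref{BallsToArcsProp} still bounds
$D(\kappa(\RR^n))$ independently of $\kappa$. So \eqref{Criterion} is
the correct criterion for any four-manifold that satisfies the last
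assertion of Theorem \ref{TsuboiThm}.

\subsection{Surfaces}

Bowden--Hensel--Webb \cite{BHW} showed that the conclusion of Theorem
\ref{TsuboiThm} is false for orientable surfaces of positive genus.
For these surfaces Corollary \ref{EbinCor} cannot be obtained by
writing a diffeomorphism as a bounded product of diffeomorphisms
supported in discs. The proof in \S\ref{VolumeSec} allows an unbounded
number of factors, because after the volume has been concentrated each
of them costs arbitrarily little.

\subsection{The sharp constant and the completion}

The diameter of the space of K\"ahler metrics in Calabi's metric is
exactly $\pi\sqrt V$ \cite{CR}. We do not know whether
$V^{-1/2}\diam_{\rE}G$ likewise depends only on the dimension. It
would also be interesting to describe the metric completion of $G$ for
the $H^1$ metric, as is done for K\"ahler metrics in \cite{CR}. By
Proposition \ref{SphereProp} and right invariance, the map
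$f\mapsto J_f$ extends continuously to the completion, with values in
$L^1$. The problem is to determine its fibers.

\end{document}
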